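\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsthm,amsmath,enumerate}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lm}{Lemma}
\newtheorem{cor}{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\e}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\BCS}{H_{\mathrm{BCS}}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\im}{Im}

\title{Poisson Statistics for Richardson--Gaudin Hamiltonians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The reduced BCS Hamiltonian on $n$ random single-particle levels is an interacting integrable system with exponentially many eigenvalues. We prove that near half filling its locally unfolded spectrum becomes Poissonian as $n\to\infty$, for every value of the coupling constant. The same holds for a random linear combination of the spin-$\frac12$ Gaudin Hamiltonians. This establishes the many-body form of the Berry--Tabor conjecture for these models.
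\end{abstract}

\section{Introduction}

Berry and Tabor \cite{BT} conjectured that the energy levels of a generic integrable quantum system look locally like a Poisson process. In many-body physics this prediction serves as a standard test of integrability, with the number of particles playing the role of the large parameter. The support for it is numerical and heuristic. See \cite{Poi} for Heisenberg and Hubbard chains, \cite{RDGR} for Richardson--Gaudin models, \cite{SSY} for ensembles of integrable matrices and \cite{CMM} for free fermions.

Rigorous results are mainly of two kinds. For a fixed number of degrees of freedom, Poissonian pair correlation is known for several families of quadratic spectra \cite{Sar,EMM,Mar,KMW}, which now include the interacting three-particle Sutherland model \cite{Lut}. A full Poisson law is known for lattice points near rough random curves \cite{Sin,Maj}. For a growing number of degrees of freedom, Tkocz, Smaczy\'nski, Ku\'s, Zeitouni and \.Zyczkowski \cite{TSKZZ} proved a Poisson limit for the tensor product of many independent $2\times2$ Haar unitary matrices. Related theorems hold for number partitioning and classical spin glasses \cite{BCMN,BK}. In the results of this second kind the eigenvectors are product states, and the levels are explicit sums of independent variables.

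We consider $n$ spins $\frac12$ with the Hamiltonian
\begin{equation}\label{eq.bcs}
 \BCS=\sum_{j=1}^n\e_j\sigma_j^z-g\,S^+S^-,\qquad S^\pm=\frac12\sum_{j=1}^n(\sigma^x_j\pm i\sigma^y_j).
\end{equation}
This is the reduced BCS model, solved by Richardson \cite{Ric}. An up spin is a Cooper pair occupying the single-particle level $\e_j$, and $g$ is the pairing strength. For small superconducting grains one takes half filling, $g$ comparable to the spacing of the $\e_j$, and often $\e_j$ from the Gaussian orthogonal ensemble \cite{Sie,DPS}.

Our purpose is to prove that in this regime the many-body spectrum is asymptotically Poissonian for every $g$. In particular the level spacings are asymptotically independent and exponential. We prove the same for a random member of the commuting family to which $\BCS$ belongs. We know of no earlier proof of the Poisson spacing law in the many-body limit of an interacting model solvable by the Bethe ansatz.

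Section \ref{sec:results} contains the definitions and the results. In Section \ref{sec:criterion} we prove a criterion for Poisson statistics in terms of the derivatives of the levels with respect to the parameters. Section \ref{sec:gaudin} gives the estimates on the Gaudin model needed to apply it, and Section \ref{sec:proofs} completes the proofs.

\section{Spectral statistics of Richardson--Gaudin Hamiltonians}\label{sec:results}

All limits are taken as $n\to\infty$, and $n$ is assumed large. The letters $c,C$ denote positive constants independent of $n$, which may change from line to line. The Euclidean norm is written $|\cdot|$.

\subsection{Background and basic definitions}

For distinct real $\e_1,\dots,\e_n$ let $A$ be the antisymmetric matrix with entries $A_{ij}=1/(\e_i-\e_j)$, $i\ne j$. For real $B\neq0$ the \textbf{Gaudin Hamiltonians} are the operators on $(\mathbb C^2)^{\otimes n}$ given by
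\[
 H_j=B\sigma^z_j+\sum_{i\neq j}A_{ji}T_{ij},\qquad T_{ij}=\tfrac12(\sigma^x_i\sigma^x_j+\sigma^y_i\sigma^y_j+\sigma^z_i\sigma^z_j).
\]
They commute with each other \cite{Gau,CRS}, and their sum is $B\sum_j\sigma^z_j$. We work in the \textbf{sector} with $M$ up spins, and we assume throughout that
\begin{equation}\label{eq.sector}
 |M-n/2|\le C\sqrt n,\qquad\text{so that}\qquad N:=\binom nM\ge c\,\frac{2^n}{\sqrt n}.
\end{equation}
For large $C$ these sectors contain all but an arbitrarily small fraction of the states. On a sector $S^+S^--\sum_{i<j}T_{ij}$ is a scalar. Hence, for $g\ne0$ and $B=-1/g$, the operator $\BCS$ equals $B^{-1}\sum_j\e_jH_j$ plus a scalar.

Let $E_1,\dots,E_N$ be a spectrum, listed with multiplicity, and let $\delta>0$. The \textbf{local density of states} is
\[
 \rho(E)=\sum_{a=1}^Nk_\delta(E-E_a),\qquad k_\delta(t)=\frac1{2\delta}e^{-|t|/\delta}.
\]
Thus $\rho/N$ is a probability density. The unfolded spectrum seen from $E$ is the point process
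\[
 \chi_E(D)=\#\{a:\ \rho(E)(E_a-E)\in D\},\qquad D\subset\R .
\]
A sequence of random spectra is \textbf{Poissonian at width $\delta$} if, for all disjoint bounded intervals $I_1,\dots,I_l$ and all integers $k_1,\dots,k_l\ge0$,
\begin{equation}\label{eq.poisson}
 \int\1\{\chi_E(I_i)=k_i,\ i=1,\dots,l\}\,\frac{\rho(E)}N\dd E\ \longrightarrow\ \prod_{i=1}^le^{-|I_i|}\frac{|I_i|^{k_i}}{k_i!}
\end{equation}
in probability. The left side involves a single realization of the spectrum, with no ensemble average. We say simply \textbf{Poissonian} if this holds for $\delta=N^{-\kappa}$ with every fixed $\kappa\in(0,1)$. In our models a window of such a width around a typical level contains exponentially many levels.

For the ordered levels $E_{(1)}\le\dots\le E_{(N)}$ put $\Delta_a=E_{(a+1)}-E_{(a)}$. The \textbf{unfolded spacings} and the \textbf{gap ratios} \cite{OH} are
\[
 s_a=\rho(E_{(a)})\Delta_a,\qquad r_a=\frac{\min(\Delta_a,\Delta_{a+1})}{\max(\Delta_a,\Delta_{a+1})},
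\]
with $0/0=0$. The ratios do not depend on the unfolding.

Finally, a random vector $\e\in\R^n$ is a \textbf{regular ensemble} if
\begin{enumerate}
\item[(A1)] $\max_j|\e_j|\le Cn$ with probability tending to $1$;
\item[(A2)] for every interval $I$ and every $k\ge1$, the probability that $I$ contains at least $k$ of the $\e_j$ is at most $(C|I|)^k/k!$;
\item[(A3)] $\e$ has a density $p$, and $\|p(\cdot+u)-p\|_{L^1}\le n^C|u|$ for all $u\in\R^n$.
\end{enumerate}
One example is $\e_j=nx_j$, where the $x_j$ are independent with a fixed compactly supported density of bounded variation. Another is $n$ times the eigenvalues of a GOE or GUE matrix with limiting spectrum $[-2,2]$. Both are checked in Lemma \ref{lm.ensembles}. The scaling makes the mean spacing of the $\e_j$ of order one.

\subsection{Statement of results}

\subsubsection{The reduced BCS Hamiltonian}

\begin{thm}\label{thm.bcs}
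Fix any $g\in\R$ and let $\e$ be a regular ensemble. Then the spectrum of $\BCS$ in a sector satisfying \eqref{eq.sector} is Poissonian.
\end{thm}

\subsubsection{A random combination of the Gaudin Hamiltonians}

Hamiltonians of the following type were used in \cite{RDGR} to test the conjecture numerically.

\begin{thm}\label{thm.gaudin}
Fix $B\ne0$. Let $\e$ be a regular ensemble, or let $\e_j=j$. Let $d_1,\dots,d_n$ be independent of each other and of $\e$, with a fixed density of bounded variation and finite mean. Then the spectrum of
\[
 \sum_jd_jH_j=B\sum_jd_j\sigma^z_j+\sum_{i<j}\frac{d_i-d_j}{\e_i-\e_j}\,T_{ij}
\]
in a sector satisfying \eqref{eq.sector} is Poissonian.
\end{thm}

Both theorems determine the quantities that are measured in numerical work.

\begin{cor}\label{cor.spacings}
In the setting of either theorem, for every $l$ the empirical distribution of $(s_a,\dots,s_{a+l-1})$ converges weakly, in probability, to the law of $l$ independent variables with density $e^{-s}$. The empirical distribution of the $r_a$ converges in the same sense to the density $2/(1+r)^2$ on $[0,1]$. In particular the mean gap ratio tends to $2\log2-1$.
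\end{cor}

\subsection{Discussion}

The plan of the proof comes from \cite[Section 4]{TSKZZ}. There the levels are indexed by sign vectors, and tuples of levels are divided into good and bad ones. A good tuple has an asymptotically factorized joint density. The probability attached to a bad tuple is controlled by its rank, and there are too few bad tuples of each rank to matter.

With interaction, the levels are no longer linear functions of the parameters. We replace the sign vector of a level by its \emph{velocity}, that is, its gradient with respect to the parameters. For $\BCS$ this is the magnetization profile $(\av{\sigma^z_j})_j$ of the eigenvector. A very small Gaussian change of the parameters hardly alters their law, yet it moves levels with nearly orthogonal velocities almost independently. (That independent displacements produce a Poisson process is a classical principle \cite{Dob}.) To count bad tuples we must show that a typical velocity lies at distance at least $e^{-o(n)}$ from all the other exponentially many velocities. This is the main difficulty, and it is resolved in Lemma \ref{lm.separation}.

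Some condition on $M$ is needed in Theorem \ref{thm.bcs}. For $M=1$ the interaction has rank one and the levels repel, which is why $\BCS$ is listed in \cite{SSY} among the exceptions to Poisson statistics. Theorem \ref{thm.bcs} shows that the exception disappears near half filling. We do not treat other filling fractions, nor models with a bounded number of parameters such as the Heisenberg chain. We also do not compare $\rho$ with the macroscopic density of states.

\section{Levels with nearly orthogonal velocities}\label{sec:criterion}

Let $\varphi_s$ be the centred normal density with standard deviation $s$. In this section constants may depend on the length $k$ of a tuple. We begin with a lemma on nearly linear functions of a Gaussian vector.

\begin{lm}\label{lm.density}
Let $\xi$ be a standard Gaussian vector and let $X_s=\av{w_s,\xi}+f_s(\xi)$, $s=1,\dots,k$, where the $f_s$ are $C^1$ and $|f_s|,|\nabla f_s|\le\eta$.
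\begin{enumerate}[(a)]
\item If the matrix with rows $w_s$ has rank $k$ and smallest singular value $\lambda\ge2\sqrt k\,\eta$, then $X$ has a density bounded by $(2/\lambda)^k$.
\item If $|w_s|=1$, $|\av{w_s,w_{s'}}|\le\eta$ for $s\ne s'$, and $\eta$ is small in terms of $k$, then the density of $X$ at $t$ equals $\prod_s\varphi_1(t_s)+O(\eta)\prod_s\varphi_2(t_s)$.
\end{enumerate}
\end{lm}

\begin{proof}
Condition on the component of $\xi$ orthogonal to all the $w_s$. Then $X=\Phi(z)=\Gamma^{1/2}z+f(z)$, where $z$ is standard Gaussian in $\R^k$, $\Gamma$ is the Gram matrix of the $w_s$, and $|f|,\|Df\|\le\sqrt k\,\eta$. Under (a), $\Phi$ is a diffeomorphism of $\R^k$ with $|\det D\Phi|\ge(\lambda/2)^k$. Under (b), we have in addition $\det D\Phi=1+O(\eta)$ and $|\Phi^{-1}(t)-t|\le C\eta(1+|t|)$. The conditional density is therefore $\exp\big(O(\eta(1+|t|^2))\big)\prod_s\varphi_1(t_s)$, which gives the claim.
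\end{proof}

Fix a sequence $R=R_n\ge n$. Call a sequence \emph{negligible} if it is $O(R^{-j})$ for every $j$.

\begin{prop}\label{prop.criterion}
Let $x\in\R^n$ be random, with a density satisfying $\|p(\cdot+u)-p\|_{L^1}\le R|u|$. Let $E_1,\dots,E_N$ be Borel functions on $\R^n$. Let $\theta\to0$ and let $\gamma$ be negligible. Suppose that with probability tending to $1$ there is a set $G$ of at least $(1-\theta)N$ indices with the following properties, where $v_a=\nabla E_a(x)$.
\begin{enumerate}[(i)]
\item For $a\in G$, the function $E_a$ is $C^2$ on the ball of radius $1/R$ about $x$, and its value, gradient and Hessian have norm at most $R$ there.
\item $|v_a|\ge1/\theta$ and $|v_a-v_b|\ge1/R$ for distinct $a,b\in G$.
\item At most $\gamma N^2$ pairs $(a,b)\in G^2$ are \emph{aligned}, meaning that $|\av{v_a,v_b}|>\theta|v_a||v_b|$.
\end{enumerate}
Then the spectrum $(E_a(x))_a$ is Poissonian at every width $\delta$ such that $\delta$ and $1/(N\delta)$ are negligible.
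\end{prop}

\begin{proof}
Write $\max(\gamma,\delta,1/(N\delta))=R^{-\omega^2}$, so that $\omega\to\infty$, and put $\tau=R^{-\omega}$. Then $\tau$ is negligible, while $\gamma$, $\delta$ and $1/(N\delta)$ are $O(\tau^j)$ for every $j$.

Let $\xi$ be an independent standard Gaussian vector in $\R^n$. The laws of $x$ and $x+\tau\xi$ differ by at most $R\tau\sqrt n\to0$ in total variation. It therefore suffices to treat the levels $E_a(x+\tau\xi)$ along an arbitrary deterministic sequence $x$ satisfying (i)--(iii). We denote these levels by $E_a$, and put $c_a=E_a(x)$. For $a\in G$ and $|\xi|\le R$, Taylor's formula gives
\begin{equation}\label{eq.taylor}
 E_a=c_a+\tau\big(\av{v_a,\xi}+f_a(\xi)\big).
\end{equation}
Cutting off the remainder smoothly between $|\xi|=R$ and $|\xi|=2R$, we obtain $f_a\in C^1(\R^n)$ with $|f_a|,|\nabla f_a|\le C\tau R^3\le\sqrt\tau$. As $\Pb(|\xi|>R)\to0$, we may use \eqref{eq.taylor} as the definition of these levels for all $\xi$. Note that $\sqrt\tau\le1/R\le\theta$ by (i) and (ii).

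Put $\beta_a=\tau\sqrt{|v_a|^2+1}$ and
\[
 \bar\rho(e)=\sum_{a\in G}\varphi_{\beta_a}(e-c_a),\qquad q(e)=\sum_{a\in G}\varphi_{2\beta_a}(e-c_a).
\]
Both functions have integral $|G|$, are bounded by $N/\tau$, and have Lipschitz constant at most $N/\tau^2$. Call $e$ a \emph{bulk point} if
\[
 \bar\rho(e)\ge N/R^2\qquad\text{and}\qquad q(e)\le\log(1/\theta)\,\bar\rho(e).
\]
The integral of $\bar\rho$ over the remaining points is $o(N)$. Indeed, all but $o(N)$ of its mass lies in $[-2R,2R]$, and the second condition fails on a set of mass at most $N/\log(1/\theta)$.

Fix bulk points $e_1,e_2$. All estimates below are uniform in them. Let $e_i'=e_i+\tau\zeta_i$, where $\zeta_1,\zeta_2$ are further independent standard Gaussian variables. For $\alpha=(a,i)\in G\times\{1,2\}$ set
\[
 D_\alpha=E_a-e_i'=c_a-e_i+\tau\big(\av{w_\alpha,(\xi,\zeta_1,\zeta_2)}+f_a(\xi)\big),
\]
where $w_{(a,1)}=(v_a,-1,0)$ and $w_{(a,2)}=(v_a,0,-1)$. A tuple of distinct indices $\alpha_s=(a_s,i_s)$, $s=1,\dots,k$, is \emph{bad} if $(a_s,a_{s'})$ is aligned for some $s\ne s'$, and \emph{good} otherwise. Note that $(a,a)$ is aligned.

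\paragraph*{Good tuples.}
Fix $i_1,\dots,i_k$. For a good tuple the unit vectors $w_{\alpha_s}/|w_{\alpha_s}|$ have mutual inner products of modulus at most $2\theta$, so Lemma \ref{lm.density}(b) applies. At most $k^2\gamma N^k$ elements of $G^k$ fail to give a good tuple. Hence the sum $P(t)$ of the joint densities of $(D_{\alpha_s})_s$ over all good tuples satisfies
\[
 P(t)=\prod_s\bar\rho(e_{i_s}+t_s)+O\Big(\theta\prod_sq(e_{i_s}+t_s)+\gamma(N/\tau)^k\Big).
\]
By the Lipschitz bounds and the definition of a bulk point,
\begin{equation}\label{eq.good}
 P(t)=(1+o(1))\prod_s\bar\rho(e_{i_s})\qquad\text{if }\max_s|t_s|\le\tau^3 .
\end{equation}
Moreover $P(t)\le C(N/\tau)^k$ for all $t$.

\paragraph*{Bad tuples.}
We claim that for fixed $L$
\begin{equation}\label{eq.bad}
 \sum_{\text{bad tuples}}\Pb\big(|D_{\alpha_s}|\le LR^2/N,\ s=1,\dots,k\big)\longrightarrow0 .
\end{equation}
The vectors $w_\alpha$ have norm at most $2R$ and are $1/R$-separated. Their last two coordinates add up to $-1$. So if $\alpha\ne\alpha'$ and $|w_{\alpha'}-tw_\alpha|=d$, then $|1-t|\le\sqrt2\,d$, and $1/R\le|w_{\alpha'}-w_\alpha|\le4Rd$. Thus $w_{\alpha'}$ is at distance at least $1/(4R^2)$ from the line spanned by $w_\alpha$.

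By symmetry we may assume that $(a_1,a_2)$ is aligned. Going through $s=1,\dots,k$, call the position $s$ \emph{free} if $w_{\alpha_s}$ is at distance at least $1/(4R^2)$ from the span of the vectors at earlier free positions. Positions $1$ and $2$ are free. Fix the set of free positions, and let $r$ be its size. These positions can be filled in at most $4\gamma N^2(2N)^{r-2}$ ways.

A candidate for any other position lies within $1/(4R^2)$ of a given subspace of dimension at most $k$. The projections of the candidates onto this subspace are $1/(2R)$-separated and have norm at most $2R$. By comparing volumes, there are at most $(9R^2)^k$ candidates.

The free vectors span a parallelepiped of volume at least $(4R^2)^{-r}$, so their smallest singular value is at least $R^{-C}$. By Lemma \ref{lm.density}(a), the corresponding variables $D_{\alpha_s}$ have a joint density bounded by $R^C\tau^{-r}$. The probability in \eqref{eq.bad} is then at most $R^C(N\tau)^{-r}$. The whole sum is at most $\gamma R^C\tau^{-k}$, which proves \eqref{eq.bad}.

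For fixed $L$ we have $L/\bar\rho(e_i)\le LR^2/N\le\tau^3$. Therefore \eqref{eq.good} and \eqref{eq.bad} show that the mixed factorial moments of the processes
\begin{equation}\label{eq.two}
 \{\bar\rho(e_i)(E_a-e_i'):\ a\in G\},\qquad i=1,2,
\end{equation}
converge to those of two independent Poisson processes of intensity one. Convergence in distribution follows by the method of moments.

\paragraph*{The local density.}
Let $\rho_G$ be the part of $\rho$ that comes from $G$, so that $\rho_G(e_1')=\sum_{a\in G}k_\delta(D_{(a,1)})$. The kernel $k_\delta$ has mass $e^{-\tau^3/\delta}$ outside $[-\tau^3,\tau^3]$. By \eqref{eq.good} and the global bound on $P$, the mean of $\rho_G(e_1')$ is $(1+o(1))\bar\rho(e_1)$, and good pairs contribute $(1+o(1))\bar\rho(e_1)^2$ to its second moment. Bad pairs contribute at most $\gamma N^2R^C\tau^{-2}$, and the diagonal at most $\bar\rho(e_1)/\delta$. Both are $o(\bar\rho(e_1)^2)$. The same applies to $e_2$, so
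\begin{equation}\label{eq.ratio}
 \rho_G(e_i')/\bar\rho(e_i)\longrightarrow1\qquad\text{in }L^2 .
\end{equation}
Since $\rho_G$ and $\bar\rho$ have the same integral, it follows that
\[
 \E\int|\bar\rho(e)-\rho_G(e+\tau\zeta_1)|\dd e=2\,\E\int\big(\bar\rho(e)-\rho_G(e+\tau\zeta_1)\big)_+\dd e=o(N).
\]
We also have $\|\bar\rho(\cdot+\tau\zeta_1)-\bar\rho\|_{L^1}\le\theta N|\zeta_1|$, because $\beta_a\ge\tau/\theta$, and $\|\rho-\rho_G\|_{L^1}\le\theta N$. With $\mu=\bar\rho*\varphi_\tau/|G|$ we conclude that
\begin{equation}\label{eq.L1}
 \E\,\|\rho/N-\mu\|_{L^1}\longrightarrow0 .
\end{equation}

\paragraph*{Conclusion.}
Now draw $e_1,e_2$ independently with density $\bar\rho/|G|$. They are bulk points with probability tending to $1$. The points $e_1',e_2'$ have density $\mu$ and are independent of each other and of $\xi$.

The levels outside $G$ do not matter. Their contribution to $\rho(e_i')/\bar\rho(e_i)$ has mean at most $\theta N/|G|$. Moreover, for $b\notin G$ and given $\xi$, the probability that $e_i$ is a bulk point and $|E_b-e_i'|\le L/\bar\rho(e_i)$ is at most
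\[
 \int\frac{\bar\rho(e)}{|G|}\cdot\frac{2L}{\bar\rho(e)}\sup_{|t|\le\tau}\varphi_\tau(E_b-e+t)\dd e\le\frac{CL}{|G|}.
\]
The sum over $b\notin G$ tends to $0$. So by \eqref{eq.ratio} the pair $(\chi_{e_1'},\chi_{e_2'})$ has the same limit as the pair \eqref{eq.two}.

Let $Z$ be the left side of \eqref{eq.poisson} with $\mu$ in place of $\rho/N$, and let $p_0$ be the right side. We have shown that $\E Z\to p_0$ and $\E Z^2\to p_0^2$. Hence $Z\to p_0$ in probability, and \eqref{eq.L1} finishes the proof.
\end{proof}

\section{Joint spectrum of the Gaudin Hamiltonians}\label{sec:gaudin}

Fix $B\ne0$. A \emph{state} is a unit joint eigenvector of the $H_j$, taken up to a phase, and $\av X$ is the expectation of an operator $X$ in it. To a state we attach
\[
 h_j=\av{H_j},\qquad m_j=\av{\sigma^z_j},\qquad Q_{ij}=\av{\partial H_i/\partial\e_j},\qquad J=2\operatorname{diag}(h)-A .
\]
For $u\in\R^n$ let $\hat u(z)=\sum_ju_j/(z-\e_j)$. Define
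\[
 W(z)=\hat h(z)+\frac34\sum_j\frac1{(z-\e_j)^2},\qquad V=B^2+W .
\]

The first lemma is known \cite{BaT,Lin,DF}. We include the proof to fix the normalization.

\begin{lm}\label{lm.quadratic}
For every state and every $j$,
\begin{gather}
 h_j^2=(Ah)_j+B^2+\frac34\sum_iA_{ji}^2,\label{eq.quad}\\
 (Jm)_j=2h_jm_j-(Am)_j=2B.\label{eq.Jm}
\end{gather}
Equation \eqref{eq.quad} holds also for the operators $H_j$ in place of the $h_j$.
\end{lm}

\begin{proof}
Write $\{\cdot,\cdot\}$ for the anticommutator. For distinct $i,j,k$ we have $T_{ij}^2=\frac34-T_{ij}$, $\{T_{ij},T_{jk}\}=T_{ik}$ and $\{\sigma^z_j,T_{ij}\}=\sigma^z_i$. Hence
\[
 H_j^2=B^2+B\sum_iA_{ji}\sigma^z_i+\sum_{i\ne j}A_{ji}^2\Big(\frac34-T_{ij}\Big)+\sum_{i<k}A_{ji}A_{jk}T_{ik}.
\]
Comparing with $\sum_iA_{ji}H_i$ by means of the identity
\begin{equation}\label{eq.partial}
 A_{ik}(A_{ji}-A_{jk})=A_{ji}A_{jk}\qquad(i,j,k\text{ distinct})
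\end{equation}
gives \eqref{eq.quad}. Equation \eqref{eq.Jm} is the expectation of $\{H_j,\sigma^z_j\}=2B+\sum_iA_{ji}\sigma^z_i$.
\end{proof}

The matrix $J$ is the Jacobian of the system \eqref{eq.quad}. We study it through the operator
\[
 \mathcal LY=Y'''-4VY'-2V'Y .
\]
This is the classical symmetric square of $\psi''=V\psi$, the separated equation of the Gaudin model \cite{Skl}.

\begin{lm}\label{lm.ode}
Fix a state. Let $y\in\R^n$, $Y=\hat y$ and $r=J^Ty$. Then
\begin{equation}\label{eq.ode}
 \mathcal LY(z)=\sum_j\left(\frac{3r_j}{(z-\e_j)^3}+\frac{2h_jr_j}{(z-\e_j)^2}+\frac{2(Q^Tr)_j}{z-\e_j}\right).
\end{equation}
\end{lm}

\begin{proof}
Both sides are rational and vanish at infinity, so it suffices to compare principal parts. Fix $j$ and put $w=z-\e_j$. By \eqref{eq.quad},
\[
 V=\frac3{4w^2}+\frac{h_j}w+h_j^2+V_1w+\cdots,\qquad Y=\frac{y_j}w+Y_0+Y_1w+Y_2w^2+\cdots,
\]
where
\[
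 V_1=-\sum_i\Big(A_{ji}^2h_i+\frac32A_{ji}^3\Big),\qquad Y_k=(-1)^k\sum_iA_{ji}^{k+1}y_i .
\]
On multiplying out, the terms in $w^{-4}$ cancel and the principal part of $\mathcal LY$ is
\[
 \frac{3(Y_0+2h_jy_j)}{w^3}+\frac{2h_j(Y_0+2h_jy_j)}{w^2}+\frac{2V_1y_j-2h_jY_1-3Y_2}{w}.
\]
Since $A$ is antisymmetric, $Y_0+2h_jy_j=r_j$. For the residue, differentiate the operator form of the $i$-th equation \eqref{eq.quad} with respect to $\e_j$ and take the expectation. This gives
\[
 (JQ)_{jj}=V_1,\qquad (JQ)_{ij}=A_{ji}^2h_j-\frac32A_{ji}^3\quad(i\ne j).
\]
Hence $(Q^Tr)_j=\sum_iy_i(JQ)_{ij}=V_1y_j-h_jY_1-\frac32Y_2$.
\end{proof}

As a first consequence we recover the simplicity of the joint spectrum, which is known in much greater generality \cite{MTV}.

\begin{lm}\label{lm.simple}
The matrix $J$ is invertible for every state, and the joint eigenspaces are one-dimensional.
\end{lm}

\begin{proof}
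If $y\ne0$, then $Y\sim bz^{-k}$ at infinity for some $b\ne0$ and $k\ge1$. Then $\mathcal LY\sim4kB^2bz^{-k-1}$, so $J^Ty\ne0$ by \eqref{eq.ode}.

Now let $B$ vary over a half-line not containing $0$. The joint eigenvalues form a continuously varying multiset of solutions of \eqref{eq.quad}. By the implicit function theorem each of them has a unique local continuation, so the number of distinct ones is constant. For large $|B|$ the vectors $h/B$ approach the $2^n$ sign vectors. Hence this number is $2^n$.
\end{proof}

The set of $\e$ with distinct coordinates is a union of convex chambers. By Lemma \ref{lm.simple}, on each chamber the $2^n$ states can be labelled so that their projections depend analytically on $\e$. Each state lies in a sector, and $\partial h_i/\partial\e_j=Q_{ij}$ by first-order perturbation theory.

We turn to quantitative bounds. Call an index $j$ \emph{isolated} if $|\e_i-\e_j|\ge1/\log n$ for all $i\ne j$. Call $\e$ \emph{admissible} if
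\begin{itemize}
\item $|\e_j|\le Cn$ for all $j$, and $|\e_i-\e_j|\ge n^{-2}$ for $i\ne j$;
\item every interval of length one contains at most $\log n$ of the $\e_j$;
\item at least $n/2$ indices are isolated.
\end{itemize}
For the rest of this section $\e$ is admissible. Then $h$, $J$ and $Q$ have norm at most $n^C$. Put
\[
 \ell=n^{0.8},\qquad K=\exp(n^{0.85}),\qquad \|F\|_t=\sup_{\im z=t}|F(z)| .
\]

\begin{lm}\label{lm.strip}
For every $u\in\R^n$ we have $|u|\le K^{1/2}\|\hat u\|_\ell$.
\end{lm}

\begin{proof}
The product $b(z)=\prod_i\tanh\frac{\pi(z-\e_i)}{4\ell}$ has modulus one on the lines $\im z=\pm\ell$. The function $b\hat u$ is holomorphic in the strip between them and vanishes at infinity there. As $|\hat u(\bar z)|=|\hat u(z)|$, the maximum principle at $z=\e_j$ gives
\[
 |u_j|\le\frac{4\ell}\pi\,\|\hat u\|_\ell\prod_{i\ne j}\coth\frac{\pi|\e_i-\e_j|}{4\ell}.
\]
There are $O(\ell\log n)$ factors with $|\e_i-\e_j|\le\ell$, each at most $n^C$. The logarithms of the others add up to at most $C\log n\sum_{k\ge0}e^{-k/\ell}\le C\ell\log n$. So the product is at most $\exp(C\ell\log^2n)$.
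\end{proof}

Call a state \emph{typical} if
\[
 \int_\R\Big(|W(x+i\ell/2)|^2+|\hat m(x+i\ell/2)|^2\Big)\dd x\le\frac\ell{\log n}.
\]
For a typical state and $t\ge\ell$, Cauchy's formula on the line $\im z=\ell/2$ and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq.small}
 \|W\|_t+\|\hat m\|_t\le\frac C{\sqrt{\log n}},\qquad \|W'\|_t\le\frac{C\ell^{1/2}t^{-3/2}}{\sqrt{\log n}} .
\end{equation}

\begin{lm}\label{lm.typical}
At most $CNn^{-0.1}\log n$ states are not typical.
\end{lm}

\begin{proof}
The numbers $W(z)$ are the eigenvalues of the normal operator
\[
 \frac34\sum_j\frac1{(z-\e_j)^2}+B\sum_j\frac{\sigma^z_j}{z-\e_j}+\sum_{i<j}\frac{T_{ij}}{(z-\e_i)(z-\e_j)},
\]
and $\hat m(z)$ is the expectation of $\sum_j\sigma_j^z/(z-\e_j)$. The operators $1$, $\sigma^z_j$, $T_{ij}$ are orthogonal for the inner product $2^{-n}\Tr X^*X'$, with norms at most one. On the line $\im z=\ell/2$ the function $D(z)=\sum_j|z-\e_j|^{-2}$ is at most $4n/\ell^2\le1$, and its integral is $2\pi n/\ell$. Hence on this line the average of $|W(z)|^2+|\hat m(z)|^2$ over all $2^n$ states is at most $CD(z)$. By Markov's inequality at most $C2^nn\ell^{-2}\log n$ states are not typical. Now use \eqref{eq.sector}.
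\end{proof}

\begin{lm}\label{lm.separation}
For a typical state, $\|J^{-1}\|\le K$. If $h',m'$ belong to any other state, then
\[
 |h-h'|\ge K^{-1},\qquad|m-m'|\ge K^{-2}.
\]
\end{lm}

\begin{proof}
Let $y$, $Y$, $r$ be as in Lemma \ref{lm.ode}. Since $\mathcal LY=O(z^{-2})$ at infinity, the residues in \eqref{eq.ode} add up to zero. So in the last term we may replace $(z-\e_j)^{-1}$ by $(z-\e_j)^{-1}-z^{-1}$. This shows that
\[
 \|\mathcal LY\|_t\le n^C|r|\,t^{-2}\qquad(t\ge\ell).
\]
By the definition of $\mathcal L$,
\[
 4B^2Y'-Y'''=-\mathcal LY-4WY'-2W'Y .
\]
On a horizontal line, $Y'$ is therefore the convolution of the right side with the kernel $e^{-2|B||x|}/(4|B|)$, whose integral is $1/(4B^2)$. With $\Lambda=\sup_{t\ge\ell}\|Y\|_t$ we get
\[
 4B^2\|Y'\|_t\le\|\mathcal LY\|_t+4\|W\|_t\|Y'\|_t+2\|W'\|_t\Lambda .
\]
By \eqref{eq.small} the middle term can be absorbed into the left side. Integrating along vertical lines from infinity, where $Y$ vanishes, and using \eqref{eq.small} again, we find
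\[
 \Lambda\le\int_\ell^\infty\|Y'\|_t\dd t\le n^C|r|+\frac{C\Lambda}{\sqrt{\log n}} .
\]
Thus $\Lambda\le n^C|r|$. Lemma \ref{lm.strip} gives $|y|\le K|J^Ty|$, which is the first assertion.

Next put $u=h-h'$, which is nonzero by Lemma \ref{lm.simple}. Subtracting the two systems \eqref{eq.quad} gives
\begin{equation}\label{eq.Au}
 (Au)_j=(h_j+h_j')u_j,\qquad\text{that is,}\qquad(Ju)_j=u_j^2 .
\end{equation}
Hence $|u|\le K|u|^2$, and $|u|\ge1/K$.

Finally, let $J'$ be the Jacobian of the second state. By \eqref{eq.Jm} we have $Jm=J'm'$, so $(J-J')m=J'(m'-m)$. Since $J-J'=2\operatorname{diag}(u)$, this gives
\[
 |u_jm_j|\le n^C|m-m'|\qquad\text{for all }j .
\]
By \eqref{eq.Au} and \eqref{eq.Jm}, near $w=z-\e_j=0$ we have
\[
 \hat u=u_j(w^{-1}+h_j+h_j')+O(w),\qquad2B+\hat m=m_j(w^{-1}+2h_j)+O(w).
\]
The product of these two functions vanishes at infinity, so
\[
 \hat u(z)\big(2B+\hat m(z)\big)=\sum_ju_jm_j\left(\frac1{(z-\e_j)^2}+\frac{3h_j+h_j'}{z-\e_j}\right).
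\]
On the line $\im z=\ell$ we have $|2B+\hat m|\ge|B|$ by \eqref{eq.small}. Hence $\|\hat u\|_\ell\le n^C|m-m'|$, and Lemma \ref{lm.strip} yields $1/K\le|u|\le K|m-m'|$.
\end{proof}

\section{The BCS Hamiltonian and random Gaudin Hamiltonians}\label{sec:proofs}

Two more lemmas are needed. The first one will show that aligned pairs are rare.

\begin{lm}\label{lm.hoeffding}
Let $X$ be a sum of at most $n$ traceless Hermitian operators of norm at most $L$, acting on disjoint sets of spins. In any orthonormal basis, at most $2^{n+1}\exp(-n^{0.96}/2)$ vectors satisfy $|\av X|>n^{0.98}L$.
\end{lm}

\begin{proof}
By Jensen's inequality, the average of $e^{t\av X}$ over the basis is at most $2^{-n}\Tr e^{tX}$. This trace factorizes, and by Hoeffding's lemma it is at most $e^{nt^2L^2/2}$. Apply Markov's inequality with $t=\pm n^{-0.02}/L$.
\end{proof}

\begin{lm}\label{lm.ensembles}
The examples given after (A1)--(A3) are regular ensembles. Every regular ensemble is admissible with probability tending to $1$.
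\end{lm}

\begin{proof}
For independent levels, (A1) is clear, (A2) is a union bound, and (A3) follows by shifting one coordinate at a time. For GOE and GUE, (A1) is the standard bound on the norm \cite{AGZ}, and (A2) is the statement of \cite[Theorem 2]{APSSS} after rescaling by $n$. The ordered levels have a density proportional to
\[
 \prod_{i<j}(\e_j-\e_i)^\beta\exp\Big(-\frac\beta{4n}\sum_j\e_j^2\Big),\qquad\beta=1,2,
\]
which vanishes on the boundary of the chamber. Integrating $(\partial_{k+1}+\dots+\partial_n)p$ gives
\[
 \E\sum_{i\le k<j}\frac1{\e_j-\e_i}=\frac1{2n}\,\E\sum_{j>k}\e_j\le Cn .
\]
All terms on the left are positive. Hence $\int|\nabla p|=\E|\nabla\log p|\le n^C$, which implies (A3).

For the second assertion let $0<t\le1$, and cover $[-Cn,Cn]$ by $O(n/t)$ intervals $[kt,(k+2)t]$. By (A2), the expected number of levels in $[-Cn,Cn]$ with a neighbour within distance $t$ is $O(nt)$. Apply this with $t=n^{-2}$ and with $t=1/\log n$. Again by (A2), the probability that some unit interval in this range contains more than $\log n$ levels is at most $nC^k/k!$ with $k=\lceil\log n\rceil$, and this tends to $0$.
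\end{proof}

In both proofs below we apply Proposition \ref{prop.criterion} with
\[
 R=\exp(n^{0.9}),\qquad\theta=n^{-0.01},\qquad\gamma=\exp(-n^{0.95}).
\]
For $\delta=N^{-\kappa}$ the sequences $\gamma$, $\delta$ and $1/(N\delta)$ are negligible. For admissible $\e$ let $\mathcal I$ be the set of isolated indices. Summing over unit intervals shows that
\begin{equation}\label{eq.logs}
 \sum_{j:\ |\e_j-\e_i|\ge1/\log n}|A_{ji}|\le C\log^2n\qquad\text{for every }i .
\end{equation}
In particular $|h_j|\le C\log^2n$ for $j\in\mathcal I$. Also, the numbers $q_i=\sum_{j\in\mathcal I}A_{ji}$ satisfy $|q_i|\le C\log^2n$ for every $i$.

\begin{proof}[Proof of Theorem \ref{thm.bcs}]
Take $x=\e$. The condition on the density is (A3). If $g=0$, the levels are linear in $\e$ and their velocities are distinct sign vectors. Then (i) and (ii) are clear, and (iii) follows from Lemma \ref{lm.hoeffding}.

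Let $g\ne0$ and $B=-1/g$. The states in the sector are eigenvectors of $\BCS$. Their energies $E_a(\e)$ are analytic on each chamber. By \eqref{eq.bcs} and first-order perturbation theory, $\nabla E_a=m^a$, the vector $m$ of the state $a$. By Lemma \ref{lm.ensembles} we may assume that $\e$ is admissible. Let $G$ be the set of typical states in the sector. Then $|G|\ge(1-\theta)N$ by Lemma \ref{lm.typical}.

\paragraph*{Condition (i).}
On the ball of radius $1/R$ about $\e$ all gaps between coordinates exceed $n^{-2}/2$. There $|E_a|$, $|m^a|$ and the first derivatives of $J$ are bounded by $n^C$, the last because $\partial h_i/\partial\e_j=Q_{ij}$. For $a\in G$ we have $\|J^{-1}\|\le K$ at the centre, hence $\|J^{-1}\|\le2K$ on the ball. Differentiating \eqref{eq.Jm} gives $\partial_jm=-J^{-1}(\partial_jJ)m$. So the Hessian of $E_a$ has norm at most $n^CK\le R$.

\paragraph*{Condition (ii).}
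The separation is given by Lemma \ref{lm.separation}. Summing \eqref{eq.Jm} over $j\in\mathcal I$ gives
\[
 n|B|\le\Big|2\sum_{j\in\mathcal I}h_jm_j-\sum_iq_im_i\Big|\le C\sqrt n\,\log^2n\;|m| .
\]
Hence $|m^a|\ge c\sqrt n/\log^2n\ge1/\theta$ for every state.

\paragraph*{Condition (iii).}
If $(a,b)$ is aligned, then $|\av{m^a,m^b}|>c\,n^{0.99}/\log^4n>n^{0.98}$. For fixed $a$ this inner product is the expectation of $\sum_jm^a_j\sigma^z_j$ in the state $b$, and $|m_j^a|\le1$. By Lemma \ref{lm.hoeffding} and \eqref{eq.sector} there are at most $\gamma N$ such states $b$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.gaudin}]
The vector $\e_j=j$ is admissible. By conditioning and Lemma \ref{lm.ensembles}, it is enough to treat a deterministic admissible sequence $\e$. Put $\lambda_j=1$ for $j\in\mathcal I$ and $\lambda_j=n^{-5}$ otherwise, and use the parameters $x_j=d_j/\lambda_j$. Their density satisfies the condition of Proposition \ref{prop.criterion}.

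The levels are linear in $x$, with velocities $v_a=(\lambda_jh^a_j)_j$. So (i) holds on the event $\max_j|d_j|\le n^2$, whose probability tends to $1$. By Lemma \ref{lm.separation}, typical states have $n^{-5}K^{-1}$-separated velocities. Since $|h_j|\le Cn^3$, the part of $v_a$ outside $\mathcal I$ has norm $o(1)$.

\paragraph*{Length of the velocities.}
Summing \eqref{eq.quad} over $\mathcal I$ gives $\sum_{j\in\mathcal I}h_j^2\ge B^2n/2+\sum_iq_ih_i$. The last sum is an eigenvalue of
\[
 X=\sum_iq_iH_i=B\sum_iq_i\sigma_i^z+\sum_{i<k}(q_i-q_k)A_{ik}T_{ik}.
\]
If $|\e_i-\e_k|\ge1/\log n$, we bound the coefficient of $T_{ik}$ by $C|A_{ik}|\log^2n$. For the remaining $O(n\log n)$ pairs, neither index is isolated. By \eqref{eq.partial} their coefficient equals $\sum_{j\in\mathcal I}A_{ji}A_{jk}=O(\log^3n)$. With \eqref{eq.logs} we get $2^{-n}\Tr X^2\le n\log^Cn$.

By Chebyshev's inequality, $|\sum_iq_ih_i|\le B^2n/4$ for all but $O(Nn^{-0.4})$ states. Let $G$ consist of the typical states in the sector that satisfy this bound. Then $|G|\ge(1-\theta)N$, and $|v_a|^2\ge B^2n/4$ for $a\in G$. This completes (ii).

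\paragraph*{Aligned pairs.}
Number the $\e_j$ in increasing order, and fix $a\in G$. Up to $o(1)$, the inner product $\av{v_a,v_b}$ is the expectation in the state $b$ of
\[
 \sum_{j\in\mathcal I}h^a_jH_j=B\sum_{j\in\mathcal I}h^a_j\sigma^z_j+\sum_{i<k}t_{ik}T_{ik}.
\]
Here $t_{ik}=0$ unless $i$ or $k$ is isolated. In that case admissibility gives $k-i\le2(\e_k-\e_i)\log^2n$, so $|t_{ik}|\le C\log^4n/(k-i)$.

For each value of $k-i$, split the pairs into two families, each consisting of disjoint pairs. Apply Lemma \ref{lm.hoeffding} to each of these at most $2n$ families and to the one-spin term. For all but $\gamma N$ states $b$ we obtain
\[
 |\av{v_a,v_b}|\le Cn^{0.98}\log^5n<\theta B^2n/4 .
\]
This proves (iii).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor.spacings}]
By passing to subsequences we may assume that, almost surely, the spectrum eventually lies in $[-n^C,n^C]$ and \eqref{eq.poisson} holds for all intervals with rational endpoints. Fix such a realization. When $E$ has density $\rho/N$, the process $\chi_E$ then converges in distribution to the Poisson process. The set $\Omega=\{E:\delta\rho(E)\ge n\}$ has probability at least $1-n^C/(N\delta)-o(1)$, which tends to $1$.

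Let $F\ge0$ be continuous with compact support in $(0,\infty)^l$. Let $u\ge0$ be continuous, supported in $[0,1]$, with integral one. For a configuration $\chi$ with ordered points $t_a$ put
\[
 \Psi(\chi)=\sum_au(t_a)F(t_{a+1}-t_a,\dots,t_{a+l}-t_{a+l-1}).
\]
This functional is nonnegative and vaguely continuous at simple configurations. Its mean for the Poisson process is $\bar F=\int F(s)e^{-s_1-\dots-s_l}\dd s$. Therefore
\[
 \liminf\frac1N\int_\Omega\Psi(\chi_E)\rho(E)\dd E\ge\bar F .
\]
The function $\log\rho$ has Lipschitz constant at most $1/\delta$. If $E\in\Omega$ and the $a$-th term of $\Psi(\chi_E)$ is nonzero, then $|E_{(a)}-E|\le\delta/n$, so $\rho(E)=(1+O(1/n))\rho(E_{(a)})$. The integral of this term against $\rho$ over $\Omega$ is thus at most $F(s_a,\dots,s_{a+l-1})+o(1)$, uniformly in $a$. Hence
\[
 \liminf\frac1N\sum_aF(s_a,\dots,s_{a+l-1})\ge\bar F .
\]
The empirical measures have mass at most one, and the limit is a probability measure on $(0,\infty)^l$. So these lower bounds imply weak convergence.

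An interval of length $\delta$ that contains a level outside $\Omega$ contains $O(n)$ levels. Hence only $n^C/\delta=o(N)$ levels lie outside $\Omega$. Together with the tightness of the $s_a$, this shows that $\rho(E_{(a+1)})/\rho(E_{(a)})=1+o(1)$ for all but $o(N)$ indices. The gap ratios therefore have the limit law of $\min(s,s')/\max(s,s')$ for independent exponential variables $s,s'$. Its distribution function on $[0,1]$ is $2r/(1+r)$.
\end{proof}

\end{document}
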